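\documentclass[a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\ve{\varepsilon}
\def\La{\Lambda}
\def\la{\lambda}
\def\vf{\varphi}
\def\vt{\vartheta}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bE{\mathbb E}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\fm{\mathfrak m}
\def\bq{\mathbf q}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Asymmetric exclusion in a bounded domain\\ with general reservoirs at the boundary}
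\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the finite-range asymmetric exclusion process in a bounded domain of $\bR^d$, $d\ge2$.
Near the boundary, particles are created, removed and moved at arbitrary rates that depend on the local shape of the lattice domain.
We prove that the density converges under Euler scaling to the entropy solution of Burgers' equation with Bardos--le Roux--N\'ed\'elec boundary conditions.
The boundary datum is an effective density, determined by the rates and by the direction of the normal.
The stationary profile follows.
In these dimensions the limit was known for reservoirs tuned to a product measure.
We construct the effective density from a half-space problem with a non-integrable relaxation term, whose energy estimate replaces the condition at the far end.
\end{abstract}

\section{Introduction}

This paper concerns an asymmetric exclusion process in a bounded domain $\Omega\subset\bR^d$, $d\ge2$, that exchanges particles with the exterior.
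Its density is expected to solve
\begin{equation}\label{eq:cl}
\left\{
\begin{aligned}
&\partial_tu+\mu\cdot\nabla[J(u)]=0,\quad t>0,\ y\in\Omega,\\
&u(0,\cdot)=u_0,\quad u|_{\partial\Omega}=b,
\end{aligned}\right.
\end{equation}
where $J(u)=u(1-u)$ and $\mu=\sum_zzp(z)$ is the drift of the jump rates $p$.
In the whole space this was proved by Rezakhanlou \cite{Rez91}.
In a bounded domain, the condition $u=b$ has to be read in the relaxed sense of \cite{BLN79,Otto96}.
The problem is to decide whether a given microscopic mechanism at the wall produces such a condition, and with which $b$.

The closest earlier result is due to Bahadoran \cite{Baha12}.
He treats a class of attractive systems in any dimension.
For exclusion on a set $\La\subset\bZ^d$, his creation and removal rates are
\begin{equation}\label{eq:tuned}
\alpha(x)=\rho\sum_{x'\notin\La}p(x-x'),\qquad \gamma(x)=(1-\rho)\sum_{x'\notin\La}p(x'-x),
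\end{equation}
where $\rho$ may vary on the macroscopic scale.
These rates extend those of Liggett \cite{Lig75}.
They keep the Bernoulli measure of density $\rho$ invariant, and this yields $b=\rho$.
For other rates, the results known to us are one-dimensional.
They include exact stationary states \cite{DEHP93}, a half-line model with a perturbed boundary \cite{Sonigo09}, and hydrodynamic limits with an accelerated symmetric part \cite{Xu22,Xu24}; see \cite{GKX24} for a recent account and for long jumps.
For $d\ge2$, condition \eqref{eq:tuned} already fails for a disc into which particles are injected at the same rate at each boundary site.
To our knowledge, no hydrodynamic limit was available for such rates.

We remove condition \eqref{eq:tuned} in all dimensions $d\ge2$.
The results can be summarized as follows.
\begin{itemize}
\item Any local choice of creation, removal and jump rates at the wall leads to \eqref{eq:cl}.
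The datum is $b(y)=\beta(n(y))$, where $n(y)$ is the inner normal and $\beta$ depends only on the rates.
\item In the stationary state, each chord of $\Omega$ parallel to $\mu$ selects its own phase, according to the values of $b$ at its two ends.
\end{itemize}

Our starting point is an idea of Xu \cite{Xu23} for the balance law $\partial_tu+\partial_xJ(u)+V(u-\varrho)=0$.
If the intensity $V$ is not integrable at one end of the interval, then an energy estimate makes the flux of entropy vanish there, and no boundary condition is needed at that end.
We apply this to the cell problem that defines $\beta$.
The cell is a half-space in which every site relaxes to density $\frac12$ with intensity $1/L$.
The wall is at one end, and the intensity is not integrable at the other.
The energy estimates of this system select the correct branch of $J^{-1}$ and bound the gradient of the density.
As with the discount in periodic homogenization \cite{LPV}, the relaxation also gives the system a finite memory.

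\subsection{Physical motivation}

In driven systems the boundary decides the phase of the bulk \cite{Krug91,PS99}.
The theory of these transitions assumes that each wall acts as a reservoir with a single effective density, even when its rates do not name one \cite{HKPS01}.

In one dimension this is plausible because the stationary current is constant, and the current determines the density up to the symmetry $u\mapsto1-u$.
For $d\ge2$ there is an obstruction.
Every function that is constant along $\mu$ is a steady entropy solution of the equation in \eqref{eq:cl}.
Nothing at the Euler level therefore prevents the wall from emitting stripes of different densities, and the mean current would then not determine the mean density.
Moreover, a wall with an irrational normal is only quasi-periodic, as in elliptic boundary layer problems \cite{GM12}.

We exclude stripes by matching two bounds at the diffusive scale $\sqrt L$.
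Below this scale, the energy estimate makes the density constant.
Above it, a variance bound makes the current deterministic.
For $d=2$ the two bounds are exactly critical, and the nonlinearity of $J$ closes the gap.

\section{Model and main results}

Fix $r_0\ge1$ and let $B=\{z\in\bZ^d;|z|\le r_0\}$.
We always assume the following.
\begin{itemize}
\item[(h1)] $d\ge2$. The function $p\ge0$ is supported in $B\setminus\{0\}$, its support generates the group $\bZ^d$, and $\mu\ne0$.
\item[(h2)] $\Omega$ is a bounded Lipschitz domain, and almost every $y\in\partial\Omega$ is \emph{regular}.
This means that $\partial\Omega$ is $\cC^1$ near $y$ and, if $n(y)$ is rational, flat near $y$.
\end{itemize}
A direction is called rational if it is a multiple of an integer vector.
Condition (h2) holds for all polytopes, for strictly convex $\cC^1$ domains, and for piecewise analytic Lipschitz domains.

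\begin{defn}
A \emph{boundary rule} $\cR$ assigns to each set $A$ with $0\in A\subseteq B$ nonnegative numbers $\alpha(A)$, $\gamma(A)$ and $p(A;z)$, $z\in A\setminus\{0\}$.
The only requirement is that $\alpha(B)=\gamma(B)=0$ and $p(B;\cdot)=p$.
\end{defn}

Let $\La\subseteq\bZ^d$, $x\in\La$ and $A=(\La-x)\cap B$.
Put $\alpha_\La(x)=\alpha(A)$, $\gamma_\La(x)=\gamma(A)$ and $p_\La(x,x+z)=p(A;z)$.
All other rates are zero.
The process in $\La$ is generated by
\begin{equation}\label{eq:gen}
\begin{aligned}
\cL f(\eta)={}&\sum_{x,x'}p_\La(x,x')\eta(x)(1-\eta(x'))\big[f(\eta^{x,x'})-f(\eta)\big]\\
&+\sum_x\big[\alpha_\La(x)(1-\eta(x))+\gamma_\La(x)\eta(x)\big]\big[f(\eta^x)-f(\eta)\big].
\end{aligned}
\end{equation}
Here $\eta^{x,x'}$ exchanges the values at $x$ and $x'$, and $\eta^x$ flips the value at $x$.
The case $\La=\bZ^d$ is called the bulk dynamics.

\subsection{Effective density}

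For $L\ge1$, the \emph{relaxed process} in $\La$ follows \eqref{eq:gen}, and in addition each site of $\bZ^d$ is refreshed by a fair coin at rate $1/L$.
It has a unique stationary version $\xi^\La$, see Lemma \ref{lem:local}.
For a unit vector $n$, let
\[
H=\{x\in\bZ^d;x\cdot n>0\},\qquad c=\mu\cdot n .
\]
We write $\nu_u$ for the Bernoulli measure of density $u$, and $\tau_x\eta=\eta(x+\cdot)$.

\begin{thm}[Effective density]\label{thm:cell}
Let $\cR$ be a boundary rule and $c\ne0$.
There is $\beta=\beta(\cR,n)\in[0,1]$ with $c(\frac12-\beta)\ge0$ such that
\begin{equation}\label{eq:cell}
\lim_{L\to\infty}L^{-d}\sum_x\Phi(\tfrac xL)\,\bE F(\tau_x\xi^H)=\int\Phi(y)\,\nu_{M(y\cdot n)}(F)\,dy
\end{equation}
for all local functions $F$ and all $\Phi\in\cC_c(\{y\cdot n>0\})$, where
\begin{equation}\label{eq:M}
M(r)=\begin{cases}\beta+r/(2c),&0\le r\le c(1-2\beta),\\ \frac12,&r>c(1-2\beta).\end{cases}
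\end{equation}
The function $\beta$ is Borel.
\end{thm}

When $c=0$ we put $\beta=\frac12$; this value plays no role.

\subsection{Hydrodynamic limit}

Let $\eta=\eta^N$ be the process in $\Omega_N=\{x\in\bZ^d;x/N\in\Omega\}$.
The rule may vary slowly along the wall.
\begin{itemize}
\item[(h3)] The rates $\alpha(x)$, $\gamma(x)$, $p(x,\cdot)$ are given by the rule $\cR_{x/N}$, where $y\mapsto\cR_y$ is continuous on $\overline\Omega$.
\item[(h4)] The variables $\eta_0(x)$ are independent, and $\bE\eta_0(\lfloor Ny\rfloor)\to u_0(y)$ in $L^1(\Omega)$.
\end{itemize}

For $u,k\in[0,1]$, the entropies $(u-k)^\pm$ have the fluxes
\[
q^+(u,k)=\mathbf 1_{u>k}[J(u)-J(k)],\qquad q^-(u,k)=\mathbf 1_{u<k}[J(k)-J(u)].
\]
Given a Young measure $\pi=\{\pi_{t,y}\}$ on $[0,1]$ and $\vf\in\cC_c^\infty(\bR\times\bR^d)$, let
\begin{align*}
\cE^\pm_k(\vf)={}&\int_0^\infty\!\!\int_\Omega\big\langle\pi_{t,y},(u-k)^\pm\partial_t\vf+q^\pm(u,k)\,\mu\cdot\nabla\vf\big\rangle\,dydt\\
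&+\int_\Omega(u_0-k)^\pm\vf(0,\cdot)\,dy .
\end{align*}

\begin{defn}\label{defn:ent}
Let $b:\partial\Omega\to[0,1]$ be measurable.
We call $\pi$ a measure-valued solution to \eqref{eq:cl} if
\begin{equation}\label{eq:ei}
\cE_k^\pm(\vf)\ge-\int_0^\infty\!\!\int_{\partial\Omega}|\mu\cdot n|\,(b-k)^\pm\vf\,d\sigma dt
\end{equation}
for both signs, all $k\in[0,1]$ and all $\vf\ge0$.
If $\pi=\delta_u$, we call $u$ an \emph{entropy solution}.
\end{defn}

The next statement reduces to a known one-dimensional theorem, see Appendix \ref{sec:chord}.

\begin{prop}\label{prop:uniq}
There is at most one measure-valued solution, and it has the form $\delta_u$.
On almost every chord of $\Omega$ parallel to $\mu$, $u$ is the one-dimensional entropy solution whose boundary data are the values of $b$ at the two ends.
\end{prop}

We always take the version of $u$ that is weakly continuous in time.

\begin{thm}[Hydrodynamic limit]\label{thm:hl}
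Assume \textnormal{(h1)--(h4)} and let $b(y)=\beta(\cR_y,n(y))$.
Then \eqref{eq:cl} has a unique entropy solution $u$.
For all $t\ge0$ and $\phi\in\cC(\overline\Omega)$,
\begin{equation}\label{eq:hl}
\lim_{N\to\infty}N^{-d}\sum_{x\in\Omega_N}\phi(\tfrac xN)\,\eta_{Nt}(x)=\int_\Omega\phi(y)u(t,y)\,dy\quad\text{in probability}.
\end{equation}
\end{thm}

Almost every $y\in\Omega$ lies on a chord parallel to $\mu$.
Let $b_-(y)\le\frac12\le b_+(y)$ be the values of $b$ at the points where this chord enters and leaves $\Omega$.

\begin{cor}[Hydrostatic limit]\label{cor:hs}
Assume \textnormal{(h1)--(h3)}, and that the set where $J(b_-)=J(b_+)<\frac14$ is negligible.
Let $u_*(y)$ be whichever of $b_-(y)$, $b_+(y)$ has the smaller value of $J$.
Under any sequence of stationary laws, the empirical density converges to $u_*$ in the sense of \eqref{eq:hl}.
\end{cor}

\begin{eg}
For the rule \eqref{eq:tuned}, the constant $\rho$ must be an entropy solution.
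Hence $\beta=\rho$ if $c>0$ and $\rho<\frac12$.

Now let $d=2$, with jumps $e_1,e_2$ at rates $p_1,p_2>0$.
Create particles at rate $\alpha<\frac12\min\{p_1,p_2\}$ at every site $x$ such that $x-e_1$ or $x-e_2$ lies outside the domain.
In the half-planes with normals $e_1$, $e_2$ and $(e_1+e_2)/\sqrt2$, these rates happen to be of the form \eqref{eq:tuned}.
The effective densities are $\alpha/p_1$, $\alpha/p_2$ and $\alpha/(p_1+p_2)$, so $\beta$ does depend on the direction.
For the other normals in the positive quadrant, the rates are not of the form \eqref{eq:tuned}.
\end{eg}

\begin{rem}
We have no closed formula for $\beta$ in general.
The proof does not cover $d=1$, where Lemma \ref{lem:var} is too weak.
Nor does it cover rates at the wall that depend on the occupation of other sites, since these may violate Lemma \ref{lem:kato}.
\end{rem}

\subsection{Organization of the paper}

Section \ref{sec:pre} collects coupling estimates.
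Section \ref{sec:energy} proves the energy estimate and the bounds at scale $\sqrt L$.
In Section \ref{sec:bd} we solve the half-space problem along subsequences and derive the boundary inequality.
The main results are proved in Section \ref{sec:proof}.
The passage from coupling to entropy inequalities follows \cite{Rez91,Baha12}.

\subsection{Notations}

Let $\partial\La$ be the set of sites within distance $2r_0$ of both $\La$ and its complement.
The surface measure on $\partial\Omega$ is $\sigma$, and $y'$ is the projection of $y$ on $n^\perp$.
The microscopic currents are
\[
g_{xx'}(\eta)=\eta(x)(1-\eta(x')),\qquad g(\eta)=\sum_zzp(z)g_{0z}(\eta),
\]
\[
\bq^+(\eta,\xi)=g(\eta\vee\xi)-g(\xi),\qquad\bq^-(\eta,\xi)=\bq^+(\xi,\eta).
\]
Thus $\nu_u(g)=\mu J(u)$.
Constants $C$ never depend on $L$ or $N$.

\section{Preliminary results}\label{sec:pre}

All processes are built from the same Poisson clocks.
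Each possible jump, creation or removal has a clock with uniform marks, and a process accepts a ring if the mark is below its rate.
A jump from $x$ to $x'$ replaces $(\eta(x),\eta(x'))$ by its increasing rearrangement.
Relaxed processes also share their refreshing clocks and coins.
Each of these maps is monotone and does not increase the number of sites at which two configurations differ.

\begin{lem}\label{lem:kato}
Let $\eta,\xi$ be two processes, and let $p_1$ be the jump rates of either one.
Let $\Delta(x)$ be the sum of the absolute differences of their rates over all clocks involving $x$.
Let $\iota=1/L$ if both are relaxed, and $\iota=0$ otherwise.
For summable $\psi\ge0$, the generator of the pair satisfies
\begin{equation}\label{eq:kato}
\begin{aligned}
\cL\sum_x\psi(\eta-\xi)^+\le{}&\sum_{x,x'}p_1(x,x')[\psi(x')-\psi(x)]\,[g_{xx'}(\eta\vee\xi)-g_{xx'}(\xi)]\\
&-\iota\sum_x\psi(\eta-\xi)^++2\sum_x\psi\Delta .
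\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
We have $(\eta-\xi)^+=\eta\vee\xi-\xi$.
If $T$ is a jump map, monotonicity gives $(T\eta-T\xi)^+\le T(\eta\vee\xi)-T\xi$, as in \cite{CM80}.
This produces the first term, with the minimum of the two jump rates in place of $p_1$.
A common creation or removal cannot increase $(\eta-\xi)^+$, and a common refreshment sets it to zero.
The rings accepted by only one process cost at most $\sum\psi\Delta$, and so does the replacement of the minimum by $p_1$.
\end{proof}

The next lemma is Liggett's ordering argument \cite{Lig76}.
We include the proof because (h1) allows totally asymmetric rates.

\begin{lem}\label{lem:order}
A translation invariant law that is stationary for the bulk dynamics is a mixture of the measures $\nu_u$.
Let $\fm$ be a translation invariant stationary law of a coupled pair $(\eta,\xi)$, and let $u,v$ be the random densities of $\eta,\xi$.
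Then
\[
\fm\big((\eta(0)-\xi(0))^\pm\big)=\fm\big((u-v)^\pm\big),\qquad\fm(\bq^\pm)=\mu\,\fm\big(q^\pm(u,v)\big).
\]
\end{lem}

\begin{proof}
Call a site $+$ or $-$ according to the sign of $\eta-\xi$.
The density of such sites is constant in time.
Hence opposite signs at $x$ and $x+z$ have probability zero if $p(z)>0$, since they would annihilate at a positive rate.
By stationarity, jump maps send cylinder events of positive probability to events of positive probability.

Suppose that $+$ at $x$ and $-$ at $x'$ has positive probability, and let $p(z)>0$.
By recurrence, there is a first site $x+jz$, $j\ge1$, that is not occupied in both configurations.
Successive jumps bring its state to $x+z$, so that state cannot be $-$.
After at most one more jump there is a $+$ at $x+z$, and $x'$ is untouched.
The sign $-$ can be advanced in the same way.
Since the support of $p$ generates $\bZ^d$, the two signs can be made to meet, a contradiction.
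Thus $\eta\le\xi$ or $\eta\ge\xi$ almost surely.

Now couple a translation invariant stationary law with $\nu_k$, using a Ces\`aro limit in time.
Since $\nu_k$ is ergodic, the law conditioned on $k<u<k'$ dominates $\nu_k$.
In the same way it is dominated by $\nu_{k'}$.
So its conditional law given $u$ is $\nu_u$.
Finally, $\eta\ge\xi$ on $\{u\ge v\}$ and $\eta\le\xi$ on $\{u\le v\}$.
The two formulas follow from the ergodic theorem.
\end{proof}

The relaxation makes the dependence on the domain local at scale $L$.

\begin{lem}\label{lem:local}
There is $\kappa>0$ such that the following hold with $e(x)=\exp(-\kappa|x|/L)$.
Two relaxed processes with the same rates satisfy
\begin{equation}\label{eq:contr}
\bE\sum_xe\,|\xi_t-\xi'_t|\le\exp(-t/2L)\;\bE\sum_xe\,|\xi_0-\xi_0'|.
\end{equation}
There is a unique stationary relaxed process $\xi^\La$, and it is a function of the past clocks.
For a fixed rule and any $\La,\La'$,
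\begin{equation}\label{eq:local}
\sum_xe(x)\,\bE|\xi^\La(x)-\xi^{\La'}(x)|\le CL\sum_{x\in\La\triangle\La'}e(x).
\end{equation}
\end{lem}

\begin{proof}
Use \eqref{eq:kato} with $\psi=e$, for both orders of the pair.
The last bracket in its first line is bounded by $(\eta-\xi)^+(x)+(\eta-\xi)^+(x')$, and $|e(x')-e(x)|\le C\kappa L^{-1}e(x)$.
For small $\kappa$, half of the relaxation term absorbs the first line.
This gives \eqref{eq:contr}, and $\xi^\La$ is obtained by sending the starting time to $-\infty$.
For two domains, $\Delta$ is bounded and supported within distance $2r_0$ of $\La\triangle\La'$, which gives \eqref{eq:local}.
\end{proof}

Note that $\xi^{\La-z}$ has the law of $\tau_z\xi^\La$, and that $\xi^{\bZ^d}$ has the law $\nu_{1/2}$.

Fix $n$.
We call a pair $(\La,y)$, $y\in\bR^d$, \emph{flat} if $\La$ coincides with $\{x;(x-y)\cdot n>0\}$ in the ball of radius $L^2$ around $y$.
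If $n$ is irrational, we allow exceptions at sites with $|(x-y)\cdot n|\le1/L$.

\begin{lem}\label{lem:flat}
For every flat pair there is $z\in\bZ^d$ such that $|z-y|\le L^{1/4}$ and
\[
L^{-d}\sum_xe(x)\,\bE|\xi^{\La-z}(x)-\xi^H(x)|\to0\quad\text{as }L\to\infty,
\]
uniformly over flat pairs.
\end{lem}

\begin{proof}
We apply \eqref{eq:local}.
Sites with $|x|>L^2/2$ make a negligible contribution.
If $n$ is rational, every lattice half-space with normal $n$ is a lattice translate of $H$, and $z$ can be taken within a bounded distance of $y$.

Let $n$ be irrational and $\theta\in(0,1)$.
Since $\bZ^d\cdot n$ is dense in $\bR$, there is $z$ with $|z-y|\le C_\theta$ and $|(z-y)\cdot n|\le\theta/2$.
For large $L$, the remaining sites of $(\La-z)\triangle H$ satisfy $|x\cdot n|\le\theta$.

Let $S$ be the set of sites with $|x\cdot n|\le\theta$ in some ball of radius $L$.
Choose $z_1\in\bZ^d$ with $2\theta<z_1\cdot n<3\theta$.
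The sets $S+jz_1$, $0\le j\le1/\theta$, are disjoint.
For large $L$, they lie in the slab $\{|x\cdot n|\le4\}$ and in a ball of radius $2L$.
Hence $|S|\le C\theta L^{d-1}$.
Summing over balls with the weight $e$, the quantity in the statement is at most $C\theta+o(1)$.
Now let $\theta\to0$ slowly with $L$.
\end{proof}

\section{Energy estimate and self-averaging}\label{sec:energy}

For finite $\La$, let $f$ be the density of the law of $\xi^\La|_\La$ with respect to $\nu_{1/2}$.
Define
\[
\cD_{x,x'}=\int\big(\sqrt{f(\xi^{x,x'})}-\sqrt{f(\xi)}\big)^2d\nu_{1/2},
\]
and define $\cD_x$ in the same way with $\xi^x$.
The following is the lattice counterpart of the viscous energy estimate in \cite{Xu23}.

\begin{lem}\label{lem:energy}
For every finite $\La$,
\[
\sum_{x,x'}p_\La(x,x')\cD_{x,x'}+\frac1L\sum_{x\in\La}\cD_x\le C|\partial\La|.
\]
\end{lem}

\begin{proof}
Stationarity and $s\log(s'/s)\le2\sqrt s(\sqrt{s'}-\sqrt s)$ give
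\[
0=\int f\,\cL\log f\,d\nu_{1/2}\le2\int\sqrt f\,\cL\sqrt f\,d\nu_{1/2}.
\]
A transition $T$ with rate $w(\xi)$ contributes to the right side
\[
-\int w\big(\sqrt{f\circ T}-\sqrt f\big)^2d\nu_{1/2}+\int w\,(f\circ T-f)\,d\nu_{1/2}.
\]
For jumps and refreshments, the first terms add up to minus one half of the left side of the claim.
The second term vanishes for refreshments, and is bounded for each creation or removal.
For a jump it equals $p_\La(x,x')\,\bE[\xi(x')-\xi(x)]$.
In the sum over jumps, the coefficient of $\bE\xi(x)$ vanishes unless $x\in\partial\La$.
\end{proof}

In the rest of this section, fix a rule and a normal with $c\ne0$, and write $\xi=\xi^H$.
Take a sequence $L\to\infty$ along which the left side of \eqref{eq:cell} converges for all $F$ and $\Phi$.
The limit is given by a family of laws indexed by $y$.
Almost all of them are translation invariant and stationary for the bulk dynamics, since the relaxation has rate $1/L$.
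By Lemma \ref{lem:order}, there are probability measures $\pi_y$ on $[0,1]$ such that
\begin{equation}\label{eq:young}
L^{-d}\sum_x\Phi(\tfrac xL)\,\bE F(\tau_x\xi)\to\int\Phi(y)\big\langle\pi_y,\nu_u(F)\big\rangle\,dy .
\end{equation}
For $v\in n^\perp$ the pair $(H,Lv)$ is flat.
By Lemma \ref{lem:flat}, $\pi_y=\pi_r$ depends only on $r=y\cdot n$.

Fix a closed ball $Q\subset\{y\cdot n>0\}$, on which constants may now depend.
Put
\[
\ell=\sqrt L,\qquad\av{A}=\frac1{|LQ|}\int_{LQ}\bE A(y)\,dy .
\]
For bounded $A$, a shift of $y$ by $O(\ell)$ changes $\av A$ by $o(1)$.
The average of a derivative of a bounded function is $O(1/L)$.

Let $\vt$ be a smooth, compactly supported probability density, and $\vt_\la=\la^{-d}\vt(\cdot/\la)$.
Define
\[
\xi^\la(y)=\sum_x\vt_\la(y-x)\xi(x),\qquad g^\la(y)=\sum_x\vt_\la(y-x)g(\tau_x\xi).
\]
For $1\le m\le\la$ we have $\xi^m*\vt_\la=\xi^\la+O(m/\la)$, and the same holds for $g$.
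If $\la=O(\ell)$ and $y$ is at distance of order $L$ from the wall, Taylor's formula gives
\begin{equation}\label{eq:cons}
\cL\xi^\la=-\dv g^\la+O(\la^{-2}+L^{-1}).
\end{equation}

We begin with a two-block estimate in the spirit of \cite{GPV88}.

\begin{lem}\label{lem:two}
For fixed $m\ge1$ and $a\in(0,1)$,
\begin{align}
\limsup_{L}\av{|\xi^m-\xi^{a\ell}|^2}&\le C(m^{-1}+a^2),\label{eq:two}\\
\limsup_{L}\av{|g^{a\ell}-\mu J(\xi^{a\ell})|}&\le Ca^2.\label{eq:repl}
\end{align}
\end{lem}

\begin{proof}
Let $\La=H\cap\{|x|\le3L^2\}$, so that $|\partial\La|\le CL^{2(d-1)}$.
Let $Q'$ be a slightly larger ball than $Q$ in the open half-space.
There are at least $L^{d-1}/C$ points $y_*\in n^\perp$ with $|y_*|\le L^2$ for which the sets $y_*+LQ'$ are disjoint.
By Lemma \ref{lem:energy}, one of these sets satisfies
\[
\sum_{x\in y_*+LQ'}\sum_zp(z)\cD_{x,x+z}\le CL^{d-1}.
\]

Let $z\in\bZ^d$ with $|z|=O(\ell)$.
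The exchange of $x$ and $x+z$ is a product of at most $C|z|$ exchanges along a path with steps in $\pm\operatorname{supp}p$.
Each of them preserves $\nu_{1/2}$.
By the Cauchy--Schwarz inequality, the average of $\cD_{x,x+z}$ over $x$ within distance $O(m)$ of $y_*+LQ$ is at most $C|z|^2/L$.

If $F$ is invariant under the exchange of $x$ and $x'$, then a change of variables gives
\begin{align*}
\bE\big[(\xi^\La(x)-\xi^\La(x'))F\big]&=\frac12\int(\xi(x)-\xi(x'))F\,\big[f(\xi)-f(\xi^{x,x'})\big]d\nu_{1/2}\\
&\le\big(\cD_{x,x'}\,\bE F^2\big)^{1/2}.
\end{align*}
Let $X=\sum_x\vt_m(y-x)[\xi^\La(x)-\xi^\La(x+z)]$.
Expand one factor of $X^2$.
In the term indexed by $x$, delete the variables at $x$ and $x+z$ from the other factor, which changes it by $O(m^{-d})$.
The previous inequality then yields
\[
\bE X^2\le Cm^{-d}+C\sum_x\vt_m(y-x)\cD_{x,x+z}.
\]
Since $(\La,y_*)$ is flat, Lemma \ref{lem:flat} transfers the averaged bound to $H$.
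Rounding a real shift to a lattice one costs $O(1/m)$.
Thus, uniformly for $v\in\bR^d$ with $|v|=O(\ell)$,
\begin{equation}\label{eq:shift}
\av{|\xi^m(\cdot+v)-\xi^m|^2}\le C\big(m^{-1}+|v|^2/L\big)+o(1).
\end{equation}
Averaging over $v$ gives \eqref{eq:two}.

By \eqref{eq:young} and the law of large numbers, $\av{|g^m-\mu J(\xi^m)|}$ vanishes as $L\to\infty$ and then $m\to\infty$.
Since $J$ is quadratic,
\[
J(\xi^m*\vt_\la)-J(\xi^m)*\vt_\la=\frac12\iint\big[\xi^m(\cdot-v)-\xi^m(\cdot-\tilde v)\big]^2\vt_\la(v)\vt_\la(\tilde v)\,dvd\tilde v .
\]
With $\la=a\ell$, \eqref{eq:shift} now gives \eqref{eq:repl}.
\end{proof}

In the direction of the drift, the density stays constant over much longer distances.
The proof adapts the identity for cubic increments of Burgers' equation from \cite{GJO15}, see also \cite{GP13}.

\begin{lem}\label{lem:drift}
For fixed $a\in(0,1)$ and $K\ge1$,
\[
\lim_{L}\ \sup_{0\le s\le K\ell}\av{|\xi^{a\ell}(\cdot+s\mu)-\xi^{a\ell}|}=0 .
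\]
\end{lem}

\begin{proof}
Let $0<a'<a$ and $\la=a'\ell$.
Write
\[
U=\xi^\la,\quad U_s=U(\cdot+s\mu),\quad w=U_s-U,\quad\partial=\mu\cdot\nabla .
\]
The function $P(w)=w|w|/2$ has the Lipschitz derivative $|w|$.
The sum over all transitions of the rate times the squared change of $w$ is $O(\la^{-d-2}+\la^{-d}L^{-1})$.
By stationarity, $\bE\cL P(w)=0$.
Hence \eqref{eq:cons} gives
\[
\av{|w|\dv\big(g^\la(\cdot+s\mu)-g^\la\big)}=o(1/\ell).
\]
Write $g^\la=\mu J(U)+R$, and integrate by parts in the terms that contain $R$.
Since $|\nabla w|\le C/\la$, \eqref{eq:repl} yields
\[
\big|\av{|w|\,\partial[J(U_s)-J(U)]}\big|\le\frac{Ca'+o(1)}\ell .
\]

On the other hand, $\partial[J(U_s)-J(U)]=(1-2U)\partial w-2w\,\partial U_s$ and $\partial_sw=\partial U_s$.
Therefore
\[
|w|\,\partial[J(U_s)-J(U)]=\partial\Big[(1-2U)P(w)-\frac{|w|^3}3\Big]-\partial_s\frac{|w|^3}3 .
\]
The first term on the right has average $O(1/L)$.
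Integrating from $s=0$, we obtain $\av{|w|^3}\le CKa'+o(1)$ for $s\le K\ell$.

Finally, $\xi^{a\ell}=U*\vt_{a\ell}+O(a'/a)$.
The upper limit of the quantity in the statement is thus at most $C(Ka')^{1/3}+Ca'/a$.
Let $a'\to0$.
\end{proof}

The last bound uses the finite memory.

\begin{lem}\label{lem:var}
Let $\omega$ be a bounded function supported in $\{|y|\le L\}$, and $G(y)=\sum_x\omega(y-x)\,n\cdot g(\tau_x\xi)$.
Then $\av{|G-\bE G|^2}\le CL\|\omega\|_{L^2}^2$.
\end{lem}

\begin{proof}
We use the Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP18}.
It bounds the variance of a square integrable functional by the integral, against the intensity, of the expected squared change caused by adding one point.
We may start the process at a finite negative time and then pass to the limit.

Add one ring at time $-s$ to a clock at the site $x$.
This creates at most two discrepancies, and their number does not increase afterwards.
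Let $\Gamma$ be the set of discrepancies at time $0$.
The change $\delta G$ of $G$ satisfies
\[
\int_{LQ}|\delta G|^2dy\le C\|\omega\|^2_{L^2}\,\big|\Gamma\cap\{|x'|\le CL\}\big|\le C\|\omega\|_{L^2}^2\sum_{x'\in\Gamma}e(x').
\]
By \eqref{eq:contr}, the expectation of the last sum is at most $Ce(x)\exp(-s/2L)$.
The clocks have bounded total rate per site.
Summing over $x$ and integrating over $s$ gives $\int_{LQ}\Var G\,dy\le CL^{d+1}\|\omega\|_{L^2}^2$.
\end{proof}

\section{Flux at the boundary}\label{sec:bd}

We first solve the half-space problem along subsequences.

\begin{prop}\label{prop:cell}
Let $c\ne0$.
Along any sequence for which \eqref{eq:young} holds, $\pi_r=\delta_{M(r)}$, where $M$ has the form \eqref{eq:M} for some $\beta$ with $c(\frac12-\beta)\ge0$.
\end{prop}

\begin{proof}
\emph{Step 1: the far end.}
Apply Lemma \ref{lem:kato} to the stationary pair $(\xi^H,\xi^{\bZ^d})$, with $\psi(x)=\Phi(x/L)$ supported away from the wall.
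Pass to the limit using Lemma \ref{lem:order}.
The functions
\[
A_\pm(r)=c\,\langle\pi_r,q^\pm(u,\tfrac12)\rangle,\qquad B_\pm(r)=\langle\pi_r,(u-\tfrac12)^\pm\rangle
\]
then satisfy $A_\pm'\le-B_\pm$ as distributions on $(0,\infty)$.
Since $A_\pm$ is bounded,\begin{equation}\label{eq:eb}
\int_0^\infty\langle\pi_r,|u-\tfrac12|\rangle\,dr<\infty .
\end{equation}
This energy bound takes the place of a boundary condition, as in \cite{Xu23}.
Indeed, $A_\pm$ is nonincreasing and $|A_\pm|\le|c|B_\pm$, so \eqref{eq:eb} forces $A_\pm(\infty)=0$.
Hence $A_\pm\ge0$.
Now $q^+(u,\frac12)<0$ for $u>\frac12$, and $q^-(u,\frac12)>0$ for $u<\frac12$.
It follows that
\begin{equation}\label{eq:branch}
c(\tfrac12-u)\ge0\quad\text{for $\pi_r$-almost every }u .
\end{equation}

\emph{Step 2: the mean current.}
Let $j(r)=c\langle\pi_r,J\rangle$.
The identity $\bE\cL\sum_x\psi\xi=0$ gives in the limit
\begin{equation}\label{eq:ode}
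j'(r)=\tfrac12-\langle\pi_r,u\rangle .
\end{equation}
Fix $a\in(0,1)$ and let $j_L(y)=n\cdot\bE g^{a\ell}(Ly)$.
By \eqref{eq:young}, $j_L$ converges weakly to $j(y\cdot n)$.
We claim that the convergence holds in $L^1_{\rm loc}(\{y\cdot n>0\})$.

Apply Lemma \ref{lem:flat} to $(H,Lv)$ and use $L^{1/4}=o(\ell)$.
This shows that $j_L(\cdot+v)-j_L\to0$ in $L^1_{\rm loc}$, uniformly in $v\in n^\perp$.
Let $\Psi$ be a smooth, compactly supported probability density on $n^\perp$.
We may then replace $j_L(y)$ by $\bar j_L(y\cdot n)$, where
\[
\bar j_L(r)=\int_{n^\perp}\Psi(v)j_L(rn+v)\,dv .
\]
By \eqref{eq:cons} and stationarity, the divergence of $y\mapsto\bE g^{a\ell}(Ly)$ is $O(a^{-2})$.
An integration by parts in $v$ shows that $\bar j_L'$ is locally bounded, uniformly in $L$.
The claim follows.

\emph{Step 3: no stripes.}
Let $K=a^{-d}$ and
\[
G(y)=\frac1{K\ell}\int_0^{K\ell}n\cdot g^{a\ell}(y+s\mu)\,ds .
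\]
This is of the form in Lemma \ref{lem:var}.
Its kernel is a probability density bounded by $C/(K\ell(a\ell)^{d-1})=Ca\ell^{-d}$.
Since $L\ell^{-d}\le1$ for $d\ge2$, we get $\av{|G-\bE G|}\le C\sqrt a$.
Step 2 gives $\av{|\bE G(y)-j(y\cdot n/L)|}\to0$.
By \eqref{eq:repl} and Lemma \ref{lem:drift},
\[
\limsup_L\av{|G-cJ(\xi^{a\ell})|}\le Ca^2 .
\]
Combining these three bounds with \eqref{eq:two},
\[
\limsup_L\av{|cJ(\xi^m(y))-j(y\cdot n/L)|}\le C(\sqrt a+m^{-1/2}).
\]
Let $m\to\infty$ using \eqref{eq:young}, and then $a\to0$.
We obtain
\[
\int_Q\big\langle\pi_{y\cdot n},|cJ(u)-j(y\cdot n)|\big\rangle\,dy=0 .
\]

Since $Q$ is arbitrary and $J$ is injective on the branch \eqref{eq:branch}, $\pi_r$ is a Dirac mass $\delta_{M(r)}$.
By \eqref{eq:ode}, $M$ is continuous on $[0,\infty)$ and $c[J(M)]'=\frac12-M$.
Thus $J(M)$ is nondecreasing, and $M'=1/(2c)$ as long as $M\ne\frac12$.
This is \eqref{eq:M} with $\beta=M(0)$.
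\end{proof}

We call any $\beta$ obtained in this way a \emph{limit density} for $(\cR,n)$.
By Lemma \ref{lem:flat}, along the corresponding sequence,
\begin{equation}\label{eq:cell-flat}
L^{-d}\sum_x\Phi\Big(\frac{x-y_*}L\Big)\bE F(\tau_x\xi^\La)\to\int\Phi(y)\,\nu_{M(y\cdot n)}(F)\,dy
\end{equation}
uniformly over flat pairs $(\La,y_*)$.

We now return to the process $\eta$ in $\Omega_N$.
As in \eqref{eq:young}, every sequence $N\to\infty$ has a subsequence and a Young measure $\pi$ such that
\begin{equation}\label{eq:young-N}
N^{-d}\int_0^\infty\sum_x\vf(t,\tfrac xN)\,\bE F(\tau_x\eta_{Nt})\,dt\to\int_0^\infty\!\!\int_\Omega\vf\,\langle\pi_{t,y},\nu_u(F)\rangle\,dydt
\end{equation}
for all local $F$ and $\vf\in\cC_c((0,\infty)\times\Omega)$.
Fix this subsequence and $k\in[0,1]$.

Let $\zeta$ be the bulk process with law $\nu_k$, coupled monotonically to $\eta$ at time zero.
Apply Lemma \ref{lem:kato} to $(\eta,\zeta)$ with $\psi=\vf(t,x/N)\mathbf1_{\Omega_N}$.
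On $\Omega_N$, the function $\Delta$ is bounded and supported in $\partial\Omega_N$.
Lemma \ref{lem:order}, (h4) and the Lipschitz property of $\Omega$ give
\begin{equation}\label{eq:rough}
\cE_k^\pm(\vf)\ge-C\int_0^\infty\!\!\int_{\partial\Omega}\vf\,d\sigma dt\qquad\text{for all }\vf\ge0 .
\end{equation}
The next proposition replaces $C$ by the constant required in \eqref{eq:ei}.

\begin{prop}\label{prop:bd}
Let $y_0\in\partial\Omega$ be regular, $n=n(y_0)$ and $c=\mu\cdot n$.
Let $\beta$ be any limit density for $(\cR_{y_0},n)$, with $\beta=\frac12$ if $c=0$.
For every $\theta>0$, there is a neighborhood $O$ of $y_0$ such that
\[
\cE_k^\pm(\vf)\ge-\big(|c|(\beta-k)^\pm+\theta\big)\int_0^\infty\!\!\int_{\partial\Omega}\vf\,d\sigma dt
\]
for all nonnegative $\vf\in\cC_c^\infty((0,\infty)\times O)$.
\end{prop}

\begin{proof}
Near $y_0$ we have $\Omega=\{y\cdot n>h(y')\}$, where $h\in\cC^1$ and $\nabla h(y_0')=0$.
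Let $L$ run through the sequence that defines $\beta$, or through the integers if $c=0$.
Choose a ball $O_L$ around $y_0$ on which $|\nabla h|\le L^{-3}$ and $|\cR_y-\cR_{y_0}|\le L^{-1}$.
If $n$ is rational, we may also require that $h$ is constant there.

Suppose that the claim fails for one of the signs.
Then there are nonnegative $\vf_L\in\cC_c^\infty((0,\infty)\times O_L)$ such that
\begin{equation}\label{eq:contra}
\int_0^\infty\!\!\int_{\partial\Omega}\vf_L\,d\sigma dt=1,\qquad\cE_k^\pm(\vf_L)<-|c|(\beta-k)^\pm-\theta .
\end{equation}

\emph{Step 1: a window near the wall.}
Fix $\ve\in(0,1)$.
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.
Define
\[
r_N(x)=\frac{x\cdot n-Nh(x'/N)}{\ve L},\qquad W(x)=\frac{\chi'(r_N(x))}{\ve L}.
\]
Let $\xi=\xi^{\Omega_N}$ be the stationary relaxed process for the fixed rule $\cR_{y_0}$.
Along a further subsequence of $N$, define a measure $\fm_L$ on triples of configurations by
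\[
\fm_L(F)=\lim_NN^{1-d}\int_0^\infty\sum_x\vf_L(t,\tfrac xN)W(x)\,\bE F\big(\tau_x(\eta,\xi,\zeta)_{Nt}\big)\,dt .
\]
Its total mass tends to $1$ as $L\to\infty$.
A fixed translation of $F$ changes $\fm_L(F)$ by $O(1/\ve L)$.
On the support of $W$, the three processes follow the bulk dynamics, apart from the relaxation of $\xi$.
Dynkin's formula thus shows that $\fm_L$ is $O(1/L)$ on the image of any local function under the bulk generator.
Let $\fm$ be a limit point of $\fm_L$.
Lemma \ref{lem:order} applies to its pairs $(\eta,\xi)$ and $(\eta,\zeta)$.
The densities of $\eta$, $\xi$, $\zeta$ under $\fm$ are denoted by $u$, $v$, $k$.

If $c\ne0$, we can identify the law of $\xi$.
Insert
\[
1=L^{1-d}\int_{n^\perp}\Psi\Big(\frac{x'-s}L\Big)\,ds
\]
in the definition of $\fm_L$.
Let $y_s$ be the point of $\partial(N\Omega)$ near $Ny_0$ with $y_s'=s$.
For large $N$, the pair $(\Omega_N,y_s)$ is flat for every $s$ that contributes, by the choice of $O_L$.
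We may replace $\vf_L(t,x/N)$ by $\vf_L(t,y_s/N)$, and $r_N(x)$ by $(x-y_s)\cdot n/(\ve L)$.
Now use \eqref{eq:cell-flat} with $\Phi(y)=\ve^{-1}\Psi(y')\chi'(y\cdot n/\ve)$.
It shows that $\xi$ has the law $\int\chi'(r)\nu_{M(\ve r)}dr$ under $\fm$.
By \eqref{eq:M},
\begin{equation}\label{eq:v}
|v-\beta|\le\ve/|c|\qquad\fm\text{-almost surely}.
\end{equation}

\emph{Step 2: two couplings.}
For $|z|\le r_0$,
\[
\chi(r_N(x+z))-\chi(r_N(x))=W(x)\,z\cdot n+O\big((\ve L)^{-2}\big),
\]
and the error is supported in a layer of width $O(\ve L)$.

Beyond the window, we compare $\eta$ with $\zeta$.
Apply Lemma \ref{lem:kato} with $\psi=\vf_L(t,x/N)\chi(r_N(x))$.
For large $L$, the rates of the two processes agree on the support of $\psi$.
Letting $N\to\infty$,
\begin{equation}\label{eq:outer}
\cE_k^\pm(\vf_L)\ge-\fm_L\big(n\cdot\bq^\pm(\eta,\zeta)\big)-O(1/\ve L).
\end{equation}
As $L\to\infty$, the right side tends to $-c\,\fm(q^\pm(u,k))$.
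If $c=0$, this already contradicts \eqref{eq:contra}.

Between the wall and the window, we compare $\eta$ with $\xi$.
Take $\psi=\vf_L(t,x/N)[1-\chi(r_N(x))]\mathbf1_{\Omega_N}$.
This function is supported in a layer of width $2\ve L$, so the terms with derivatives of $\vf_L$ vanish as $N\to\infty$.
Neither process has jumps between $\Omega_N$ and its complement.
The rates differ only by the relaxation and by the variation of the rule, so $\Delta\le C/L$ on the support of $\psi$.
Hence, for both signs,
\[
\fm_L\big(n\cdot\bq^\pm(\eta,\xi)\big)\le C\ve+O(1/\ve L).
\]
The functions $q^\pm$ are $1$-Lipschitz in each variable.
Letting $L\to\infty$ and using \eqref{eq:v},
\begin{equation}\label{eq:inner}
c\,\fm\big(q^\pm(u,\beta)\big)\le C\ve .
\end{equation}

\emph{Step 3: from the level $\beta$ to the level $k$.}
Let $c>0$, so that $\beta\le\frac12$.
As functions of $k$, $q^+(u,k)$ is nonincreasing on $[0,\frac12]$ and nonpositive on $[\frac12,1]$, while $q^-(u,k)$ is nondecreasing on $[0,\frac12]$.
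Together with the Lipschitz bound, \eqref{eq:inner} gives
\[
c\,\fm\big(q^\pm(u,k)\big)\le|c|(\beta-k)^\pm+C\ve .
\]
The same holds for $c<0$, because $q^\pm(1-u,1-k)=-q^\mp(u,k)$.
For small $\ve$, this and \eqref{eq:outer} contradict \eqref{eq:contra}.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

We first prove \eqref{eq:hl} for any admissible choice of the boundary datum.
The uniqueness of the limit density will follow from it.

\begin{prop}\label{prop:hl}
Let $b$ be measurable on $\partial\Omega$.
Suppose that $b(y)$ is a limit density for $(\cR_y,n(y))$ at almost every point where $\mu\cdot n(y)\ne0$.
Then \eqref{eq:cl} has an entropy solution $u$, and \eqref{eq:hl} holds.
\end{prop}

\begin{proof}
Let $\pi$ be as in \eqref{eq:young-N}.
By \eqref{eq:rough}, $\cE_k^\pm$ is a Radon measure.
Its negative part has the form $\varkappa\,d\sigma dt$ on $(0,\infty)\times\partial\Omega$, with $\varkappa$ bounded.
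Proposition \ref{prop:bd} bounds $\varkappa$ near each regular point $y_0$.

Almost every $y_0$ is a Lebesgue point of $y\mapsto\int_I\varkappa(t,y)dt$ for all intervals $I$ with rational ends.
At such a regular point we let $\theta\to0$, and obtain
\[
\varkappa(t,y_0)\le|\mu\cdot n(y_0)|\,(b(y_0)-k)^\pm\quad\text{for almost all }t .
\]
So $\pi$ satisfies \eqref{eq:ei}.
By Proposition \ref{prop:uniq}, $\pi=\delta_u$, and $u$ does not depend on the subsequence.

By \eqref{eq:young-N} and the law of large numbers, averages of $\eta_{Nt}$ over blocks of side $m$ converge to $u$ in $L^1$ of probability, space and bounded time intervals, as $N\to\infty$ and then $m\to\infty$.
Hence \eqref{eq:hl} holds after averaging over a time interval $[t,t+s]$.
Let $\phi\in\cC_c^\infty(\Omega)$.
In macroscopic time, the sum in \eqref{eq:hl} has bounded drift, and its martingale part has variance $O(N^{-d})$.
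We may therefore let $s\to0$.
General $\phi$ follow by approximation, since $0\le\eta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cell}]
Let $c>0$.
Take for $\Omega$ a cube having a face with inner normal $n$, use the fixed rule $\cR$, and start from the empty configuration.
Proposition \ref{prop:hl} applies with any choice of a limit density for each face.

On a chord entering through the given face, the solution for small times is the rarefaction wave from $\beta$ to $0$.
Its mass is $|\mu|J(\beta)t$, which determines $\beta\in[0,\frac12]$.
The particle system does not depend on our choice, so the limit density is unique.
For $c<0$, start from the full configuration and count holes.

Proposition \ref{prop:cell} now gives \eqref{eq:cell} along the whole sequence.
For fixed $L$, $\bE\xi^H(x)$ is a Borel function of $(\cR,n)$.
We recover $\beta$ from it by letting $L\to\infty$ in \eqref{eq:cell} and then concentrating $\Phi$ near the wall.
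Hence $\beta$ is Borel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hl}]
By Theorem \ref{thm:cell}, $b(y)=\beta(\cR_y,n(y))$ is measurable.
Apply Propositions \ref{prop:hl} and \ref{prop:uniq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hs}]
Let $u^0$ and $u^1$ be the entropy solutions with initial data $0$ and $1$.
The process started empty is stochastically increasing, and the process started full is decreasing.
So $u^0$ and $u^1$ are monotone in time.
Their limits are steady solutions, and both equal $u_*$ by Lemma \ref{lem:steady}.

At every time, a stationary law lies stochastically between the laws of these two processes.
For $\phi\ge0$, apply Theorem \ref{thm:hl} to both at time $t$, and let $t\to\infty$.
\end{proof}

\appendix

\section{The limit equation along chords}\label{sec:chord}

We use the following case of Vovelle's uniqueness theorem for entropy process solutions \cite{Vov02}, which extends \cite{Otto96}.
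Let $I=(s_-,s_+)$ be a bounded interval, and let $u_0$ and $b_\pm$ take values in $[0,1]$.
Suppose that a Young measure $\pi$ on $[0,1]$ satisfies
\begin{equation}\label{eq:1d}
\begin{aligned}
&\int_0^\infty\!\!\int_I\big\langle\pi,(u-k)^\pm\partial_t\vf+|\mu|q^\pm(u,k)\partial_s\vf\big\rangle\,dsdt+\int_I(u_0-k)^\pm\vf(0,\cdot)\,ds\\
&\qquad\ge-|\mu|\int_0^\infty\big[(b_--k)^\pm\vf(t,s_-)+(b_+-k)^\pm\vf(t,s_+)\big]dt
\end{aligned}
\end{equation}
for both signs, all $k\in[0,1]$ and all nonnegative $\vf\in\cC_c^\infty(\bR^2)$.
Then $\pi=\delta_u$, where $u$ is the unique entropy solution in the sense of Otto.

\begin{proof}[Proof of Proposition \ref{prop:uniq}]
Apply the area formula to the projection of $\partial\Omega$ on $\mu^\perp$.
Almost every line parallel to $\mu$ meets $\partial\Omega$ in finitely many points, all of them regular and with $\mu\cdot n\ne0$.
Such a line meets $\Omega$ in finitely many chords with disjoint closures.
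The same formula disintegrates $|\mu\cdot n|d\sigma$ into masses $|\mu|$ at the ends of these chords.

In \eqref{eq:ei}, take the product of a test function on $\mu^\perp$ and a test function of time and the coordinate along $\mu$.
Let the second factor and $k$ run through countable dense sets.
This gives \eqref{eq:1d} on almost every chord, and Vovelle's theorem applies.
\end{proof}

The steady solutions give the classical phase diagram \cite{Lig75,PS99,Baha12}.
We recall the argument.

\begin{lem}\label{lem:steady}
Let $b_-\le\frac12\le b_+$, and exclude the case $J(b_-)=J(b_+)<\frac14$.
The only steady entropy solution on $I$ is the constant equal to whichever of $b_\pm$ has the smaller value of $J$.
\end{lem}

\begin{proof}
The levels $k=0$ and $k=1$ in \eqref{eq:1d} show that $J(u)$ is a constant $j$.
The level $k=\frac12$ shows that $\mathbf1_{u>1/2}(j-\frac14)$ is nonincreasing.
So $u$ is nondecreasing and has at most one jump.

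The levels $k=b_-$ and $k=b_+$ give
\[
u(s_-)\ge b_-,\qquad u(s_+)\le b_+,\qquad j\le\min\{J(b_-),J(b_+)\}.
\]
Hence $u(s_-)\le\frac12$ implies $u(s_-)=b_-$, and $u(s_+)\ge\frac12$ implies $u(s_+)=b_+$.
A jump would give $J(b_-)=J(b_+)<\frac14$, which is excluded.
Thus $u$ is a constant, equal to $b_-$ or $b_+$, and $j$ is the minimum above.
\end{proof}

\end{document}
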